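# Uniqueness of weak solutions to the periodic Ladyzhenskaya equations for all p > 11/5

Claude

*Autonomous unpublished manuscript*

**Abstract.** Weak solutions of Ladyzhenskaya's three-dimensional fluid model with $L^2$ initial data have been known to be unique for growth exponents $p\ge 5/2$ since the 1960s. On the torus we prove uniqueness in the whole energy-subcritical range $p>11/5$. At $p=11/5$ we prove it for data of any positive Sobolev regularity. The main tool is everywhere interior $C^{1,\beta}$ regularity for the steady three-dimensional $p$-Stokes system with $2\le p\le 2.26$.

## 1. Introduction

On $\mathbb T^3=(\mathbb R/\mathbb Z)^3$ consider
$$u_t+u\cdot\nabla u-\operatorname{div}S(Du)+\nabla\pi=0,\qquad \operatorname{div}u=0,\qquad u(0)=u_0. \tag{1}$$
Here $Du$ is the symmetric gradient and $S(A)=a(|A|)A$ on the space $\mathrm{Sym}$ of symmetric $3\times3$ matrices. We assume $p\ge2$, $a\in C[0,\infty)\cap C^1(0,\infty)$, and, for some $c_0>0$,
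$$a(t)\ge c_0t^{p-2},\qquad 0\le ta'(t)\le(p-2)a(t). \tag{2}$$
Examples are Ladyzhenskaya's law $\nu_0+\nu_1t^{p-2}$, Carreau's law $(1+t^2)^{(p-2)/2}$, and the pure power law $t^{p-2}$. By (2), $a(t)\le a(1)(1+t)^{p-2}$, and $S'(A)$ is symmetric with eigenvalues in $[a(|A|),(p-1)a(|A|)]$.

A *weak solution* is a solenoidal $u\in L^\infty(0,T;L^2)\cap L^p(0,T;W^{1,p})$ that satisfies (1) against solenoidal test functions. For $p\ge11/5$ it is classical [La, Li, MNRR] that one exists for every solenoidal $u_0\in L^2$. In this range every weak solution lies in $C([0,T];L^2)$ and is an admissible test function. Thus the energy equality holds, and the difference $w=u-v$ of two weak solutions satisfies
$$\frac12\frac{d}{dt}\|w\|_2^2+\int (S(Du)-S(Dv)):Dw=-\int w\cdot(Du)w. \tag{3}$$

### Previous results

The following uniqueness results concern $a(0)>0$.

- Ladyzhenskaya [La] proved uniqueness for $L^2$ data when $p\ge5/2$.
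- In the periodic case, uniqueness holds for $p\ge11/5$ and $H^1$ data [MNRR].
- With no-slip conditions, Bulíček, Ettwein, Kaplický and Pražák [BEKP] proved for $p>11/5$ that solutions which agree on an initial time interval agree afterwards.
- Bulíček, Kaplický and Pražák [BKP] extended this to $p=11/5$ and proved uniqueness for $W^{1,p}$ data. They note that uniqueness in the energy class is open in general.

The exponent $11/5$ is critical for the scaling of the energy. Below it, Burczak, Modena and Székelyhidi [BMS] constructed non-unique distributional solutions. To my knowledge, $5/2$ has remained the best threshold for $L^2$ data.

For the steady system, full $C^{1,\beta}$ regularity is known in two dimensions [KMS], and partial regularity in three [FS, AM]. I know of no earlier everywhere regularity theorem for large solutions in three dimensions that reaches $p=11/5$.

### New results

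**Theorem 1.** *Assume (2) with $p\ge11/5$, and suppose that $a(0)>0$ or $p\le2.26$. Let $u_0\in L^2(\mathbb T^3)$ be solenoidal. If $p=11/5$, assume also that $u_0\in H^\varepsilon$ for some $\varepsilon>0$. Then (1) has exactly one weak solution on every interval $[0,T]$.*

*If $p\le2.26$, then $Du\in L^1(0,T;L^\infty)$. If $p>11/5$, the solution map $L^2\to C([0,T];L^2)$ is Lipschitz on bounded sets.*

Write $[F]$ for the $C^{1/4}$ seminorm.

**Theorem 2.** *Assume (2) with $2\le p\le2.26$. Let $B_R\subset\mathbb R^3$ and $F\in C^{1/4}(\overline{B_R};\mathrm{Sym})$. Let $u\in W^{1,p}(B_R)$ solve weakly*
$$\operatorname{div}(S(Du)-F)=\nabla\pi,\qquad\operatorname{div}u=0. \tag{4}$$
*Then $u\in C^{1,\beta}_{\rm loc}(B_R)$ for an absolute $\beta>0$. Moreover, with $C=C(p,c_0)$,*
$$\sup_{B_{R/2}}|Du|\le CR^{-3/2}\|Du\|_{L^2(B_R)}+C\big(R^{1/4}[F]\big)^{1/(p-1)}. \tag{5}$$

No-slip boundaries, and general $L^2$ data at $p=11/5$, are not settled here.

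### Method

Bulíček, Majdoub and Málek [BMM], following [MNR], solve a nonlinear pressure equation on $\mathbb R^3$ by contraction. They compose a singular integral of known $L^2$ norm with a pointwise map of small Lipschitz constant. They combine this with higher differentiability estimates.

We apply the same contraction to the equation for the strain, in a norm that measures Hölder continuity at one point. The viscosity has unbounded contrast, but the contraction still closes at points where $|Du|$ is nearly maximal.

Weighted norms with explicit constants go back to Cordes and Koshelev [Ko]. We also borrow nonlinear interpolation [Ta], the alternative between degenerate and nondegenerate scales [Uh], and the idea of combining time regularity with steady estimates [NS].

## 2. A weighted bound for the Stokes projection

Let $\mathbb P$ be the Leray projection, and put $\Pi=2D\Delta^{-1}\mathbb P\operatorname{div}$. The symbol $\Pi(n)$, $n=\xi/|\xi|$, is the orthogonal projection of $\mathrm{Sym}$ onto $\{n\otimes b+b\otimes n:b\perp n\}$.

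Fix $\alpha=1/15$ and $L=200$. For $g:\mathbb R^3\to\mathrm{Sym}$ set
$$\|g\|_X^2=\int|g|^2|x|^{-3-2\alpha}dx,\qquad \|g\|_Y^2=\int|\nabla g|^2|x|^{-1-2\alpha}dx.$$
Let $X=\{\|g\|_X<\infty\}$ and $Y=\{g\in X\cap H^1_{\rm loc}(\mathbb R^3\setminus0):\|g\|_Y<\infty\}$. Define
$$\|g\|_*^2=\inf_{g_1\in Y}\big(\|g_1\|_Y^2+L\|g-g_1\|_X^2\big).$$
Let $Z$ consist of those $h\in L^2(\mathbb R^3)$ for which $h^\circ:=h-h(0)\in X$ for some constant matrix $h(0)$. This constant is unique.

**Lemma 3.**

(a) $\|g\|_*\le\sqrt L\,\|g\|_X\le213\|g\|_*$.

(b) *If $G:\mathrm{Sym}\to\mathrm{Sym}$ is $k$-Lipschitz and $G(0)=0$, then* $\|G(g)\|_*\le k\|g\|_*$.

(c) $\Pi Z\subset Z$, *and* $\|(\Pi h)^\circ\|_*\le1.45\,\|h^\circ\|_*$.

*Proof.* For (b), use $G(g_1)$ as a competitor in the infimum.

For $z=\alpha+i\tau$, let $g_l(\tau)$ be the component of spherical harmonic degree $l$ of $\theta\mapsto\int_0^\infty g(r\theta)r^{-z-1}dr$, taken entry by entry. Put
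$$m_l=\alpha^2+\tau^2+l(l+1),\qquad \mu_l=\frac{Lm_l}{L+m_l}.$$
Plancherel's theorem in $\log r$ gives
$$\|g\|_X^2=\frac1{2\pi}\int\sum_l\|g_l\|_{L^2(S^2)}^2\,d\tau .$$
The same formula with weights $m_l$ gives $\|g\|_Y^2$. Minimizing mode by mode, the formula with weights $\mu_l$ gives $\|g\|_*^2$. Since $1\le L/\mu_l\le1+L/\alpha^2=45001<213^2$, part (a) follows.

For (c), first let $h\in C_c^\infty$.

*Reduction to the sphere.* Write $h(x)=\int e^{ix\cdot\xi}\hat h(\xi)d\xi$ and $H(n)=\int_0^\infty\hat h(\rho n)\rho^{2+z}d\rho$. Let $H_l$ be the degree $l$ part of $H$, and $j_l$ the spherical Bessel function. The Funk–Hecke formula and Fubini's theorem give $(h^\circ)_l=4\pi i^lb_lH_l$, where
$$b_l=\int_0^\infty(j_l(t)-\delta_{l0})t^{-z-1}dt=\sqrt\pi\,2^{-z-2}\frac{\Gamma((l-z)/2)}{\Gamma((l+z+3)/2)}.$$
All these integrals converge absolutely. The same calculation applies to $\Pi h$, with $H(n)$ replaced by $\Pi(n)H(n)$. It therefore suffices to bound multiplication by $\Pi(n)$, for each $\tau$, in the norm
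$$|H|_\omega^2=\sum_l\omega_l\|H_l\|_{L^2(S^2)}^2,\qquad\omega_l=\mu_l|b_l|^2.$$

*Ratios of the weights.* Since $b_l/b_{l+2}=(l+3+z)/(l-z)$, we have
$$\frac{\omega_l}{\omega_{l+2}}=A_lB_l\,\frac{L+m_{l+2}}{L+m_l},$$
where
$$A_l=\frac{|l+3+z|^2}{m_{l+2}}=1+\frac{(1+2\alpha)(l+3)}{m_{l+2}},\qquad B_l=\frac{m_l}{|l-z|^2}=1+\frac{(1+2\alpha)l}{|l-z|^2}.$$
Each of the three factors is at least $1$ and is largest at $\tau=0$. Let $Q_l$ be the value of $A_lB_lA_{l+2}B_{l+2}$ at $\tau=0$. Then
$$\frac{\omega_l}{\omega_{l+4}}\le Q_l\Big(1+\frac{8l+20}{200+l^2+l}\Big).$$
The formulas for $A_l,B_l$ show that $Q_l$ decreases for $l\ge1$. Also,
$$Q_0=\Big(\frac{46\cdot76}{29}\Big)^2\frac1{4501}<3.3,\qquad Q_1=\Big(\frac{61\cdot91}{14\cdot44}\Big)^2\frac{451}{6751}<5.43,$$
$$Q_2=\Big(\frac{76\cdot106}{29\cdot59}\Big)^2\frac{1351}{9451}<3.3.$$
The factor multiplying $Q_l$ is always at most $3/2$, and it equals $230/202$ for $l=1$. Hence, for all $l$ and $\tau$,
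$$\omega_{l+4}\le\omega_{l+2}\le\omega_l\le\tfrac{25}4\,\omega_{l+4}. \tag{6}$$

*Invariant blocks.* The group $SO(3)$ acts on $L^2(S^2;\mathrm{Sym}\otimes\mathbb C)$ by $H(n)\mapsto OH(O^Tn)O^T$. Multiplication by $\Pi(n)$ and the projections $H\mapsto H_l$ commute with this action and with $H(n)\mapsto H(-n)$. Decompose the space by parity and by the degree $j$ of the irreducible representation. The resulting blocks are invariant under all these operators, and they are mutually orthogonal in both the usual and the weighted inner product.

The representation $\mathrm{Sym}$ has components of degrees $0$ and $2$. By the Clebsch–Gordan rule, a block contains only harmonics with $|l-j|\le2$, all of one parity. So by (6), the weights in a block satisfy $\omega_{\max}/\omega_{\min}\le25/4$.

Let $H$ lie in one block, and put $H'=\Pi H$ and $H''=H-H'$. These are orthogonal in $L^2(S^2)$. If $\bar\omega$ is the harmonic mean of $\omega_{\min}$ and $\omega_{\max}$, then $|1-\bar\omega/\omega_l|\le21/29$ in the block. This gives Wielandt's inequality
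$$|\langle H',H''\rangle_\omega|=\Big|\sum_l(\omega_l-\bar\omega)\langle H'_l,H''_l\rangle\Big|\le\tfrac{21}{29}|H'|_\omega|H''|_\omega .$$
Consequently $|H|_\omega^2\ge(1-(21/29)^2)|H'|_\omega^2=(20/29)^2|H'|_\omega^2$. This proves (c) for $h\in C_c^\infty$.

For general $h\in Z$, choose $h_k\in C_c^\infty$, equal to $h(0)$ near $0$, with $h_k-h\to0$ in $L^2\cap X$. Then $(\Pi h_k)^\circ$ converges in $X$ and $\Pi h_k\to\Pi h$ in $L^2$. So the constants $(\Pi h_k)(0)$ converge, and (c) passes to the limit. ∎

## 3. Contraction at a point of nearly maximal strain

**Proposition 4.** *Let $b:[0,\infty)\to(0,\infty)$ be continuous, locally Lipschitz on $(0,\infty)$, and satisfy $0\le tb'\le0.26\,b$. Let $u\in H^1(B_r(x_0))$ solve (4) with stress $b(|A|)A$ and $F\in C^{1/4}$. Suppose that $M>0$ and $A_0\in\mathrm{Sym}$ satisfy*
$$b(|Du|)=b(\min\{|Du|,M\})\ \text{a.e.},\qquad |A_0|\ge0.99M,\qquad \int_{B_r}\frac{|Du-A_0|^2}{|x-x_0|^{3+2\alpha}}<\infty.$$
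*Then, with an absolute constant $C$,*
$$|A_0|+r^\alpha\Big(\int_{B_{r/2}}\frac{|Du-A_0|^2}{|x-x_0|^{3+2\alpha}}\Big)^{1/2}\le C\Big(r^{-3/2}\|Du\|_{L^2(B_r)}+\frac{r^{1/4}[F]}{b(M)}\Big). \tag{7}$$

*Proof.* By translation, scaling and subtraction of a constant, assume $x_0=0$, $r=M=b(1)=1$ and $F(0)=0$. We may redefine $b=1$ on $[1,\infty)$. Then $t^{0.26}\le b(t)\le1$ for $t\le1$.

Put $S=b(|Du|)Du$ and $\mathcal N=\|Du\|_{L^2(B_1)}+[F]$. Subtract a rigid motion from $u$ and a constant from $\pi$. The inequalities of Korn and Nečas then give $\|u\|_2+\|\pi\|_2\le C\mathcal N$.

*Splitting the stress.* Let $c=0.78$ and $b_1=\max\{b,0.3\}$. Write $cA-b(|A|)A=G(A)+E(A)$, where
$$G(A)=(c-b_1(|A|))A,\qquad E(A)=(b_1-b)(|A|)A.$$
The derivative of $b_1(|A|)A$ is symmetric with eigenvalues in $[0.3,1.26]$. So $G$ is $0.48$-Lipschitz.

With $t=|A|$ we have $|E(A)|\le t(0.3-t^{0.26})_+$. This vanishes for $t\ge0.01$. Its maximum is attained at $t_*=4.2^{-50/13}<0.00402$ and equals $13t_*/210<0.00025$. Since $|A_0|\ge0.99$,
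$$|E(A)|\le\frac{0.00025}{0.98}|A-A_0|\quad\text{for all }A. \tag{8}$$

*Localization.* Take $\eta\in C_c^\infty(B_1)$ with $0\le\eta\le1$ and $\eta=1$ on $B_{1/2}$. Put $h=\eta Du$, so that $h\in Z$ and $h(0)=A_0$. We have the identity
$$ch=\Pi\big(G(h)+E(h)\big)+\rho, \tag{9}$$
where
$$\rho=c(I-\Pi)h+\Pi(\eta S)+\Pi\big(\eta\,(G+E)(Du)-(G+E)(h)\big).$$
The two equations in (4) give
$$(I-\Pi)h=\nabla^2\Delta^{-1}(u\cdot\nabla\eta)-(I-\Pi)\operatorname{sym}(u\otimes\nabla\eta),$$
$$\Pi(\eta S)=\Pi(\eta F)+2D\Delta^{-1}\mathbb P\big((S-F-\pi I)\nabla\eta\big).$$
Since $1/4>\alpha$, Lemma 3 gives $\|(\Pi(\eta F))^\circ\|_*\le C[F]$.

Every other term of $\rho$ is a homogeneous multiplier of order $0$ or $-1$ applied to a function supported in $\{1/2\le|x|\le1\}$ with $L^2$ norm at most $C\mathcal N$. The kernels are smooth away from the origin. So these terms are bounded by $C\mathcal N$ in both $L^2(\mathbb R^3)$ and $C^1(B_{1/4})$. Thus $\rho\in Z$ and $\|\rho^\circ\|_*\le C\mathcal N$.

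*Contraction.* Apply Lemma 3 to (9), using part (b) for $G(A_0+\cdot)-G(A_0)$ and (8) for $E$. This gives
$$0.78\|h^\circ\|_*\le1.45\Big(0.48+213\cdot\frac{0.00025}{0.98}\Big)\|h^\circ\|_*+C\mathcal N\le0.775\|h^\circ\|_*+C\mathcal N.$$
Hence $\|h^\circ\|_X\le C\mathcal N$. Since $h^\circ=Du-A_0$ on $B_{1/2}$ and $h^\circ=-A_0$ outside $B_1$, this proves (7). ∎

## 4. Proof of Theorem 2

**Approximation.** Put $a_k(t)=a(\min\{t,k\})+1/k$. Choose smooth $F_k\to F$ uniformly, with $[F_k]\le C[F]$. Let $W(A)=\int_0^{|A|}ta(t)\,dt$, and define $W_k$ in the same way from $a_k$.

Let $u_k$ minimize $\int_{B_R}(W_k(Dv)-F_k:Dv)$ over solenoidal $v\in u+H_0^1$. Its stress is Lipschitz and strongly monotone, so the standard difference quotient argument gives $u_k\in H^2_{\rm loc}$.

Since $c|A|^2-C\le W_k(A)\le W(A)+|A|^2/(2k)$, the sequence $u_k$ is bounded in $H^1$. Let $\bar u$ be a weak limit point. For $k\ge j$, $W_k$ dominates the convex potential of $a(\min\{t,j\})$. Lower semicontinuity, followed by $j\to\infty$, gives
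$$\int (W(D\bar u)-F:D\bar u)\le\int (W(Du)-F:Du).$$
By Korn's inequality, $\bar u-u\in W_0^{1,p}$. Since $u$ is the unique minimizer in its Dirichlet class, $\bar u=u$.

Write $D_k=Du_k$. As $H^1_{\rm loc}\subset W^{\alpha,2}_{\rm loc}$, the finiteness hypothesis of Proposition 4 holds on interior balls with $A_0=D_k(x_0)$, for almost every $x_0$. We apply the proposition only at such points.

**The supremum bound.** Apply Proposition 4 with $M=k$ at points where $|D_k|\ge k$. It shows that $D_k$ is locally bounded.

Now fix a ball $B_\rho\Subset B_R$ and radii $\rho/2\le r<r'\le\rho$. Put $M=\operatorname{ess\,sup}_{B_{r'}}|D_k|$. If $\operatorname{ess\,sup}_{B_r}|D_k|>0.99M$, then (7) yields
$$M\le C(r'-r)^{-3/2}\|D_k\|_{L^2(B_\rho)}\quad\text{or}\quad Ma_k(M)\le C\rho^{1/4}[F].$$
For large $k$, the second case forces $M<k$, and then $c_0M^{p-1}\le C\rho^{1/4}[F]$. So in all cases
$$\|D_k\|_{L^\infty(B_r)}\le0.99\|D_k\|_{L^\infty(B_{r'})}+\frac{C\|D_k\|_{L^2(B_\rho)}}{(r'-r)^{3/2}}+C(\rho^{1/4}[F])^{1/(p-1)}.$$
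The usual iteration lemma [Gi, Lemma 6.1] removes the first term on the right. This gives (5) for $u_k$ on $B_\rho$, uniformly for large $k$.

**The Hölder bound.** Suppose that on a ball $B_r\Subset B_R$
$$|D_k|\le M,\qquad r^{1/4}[F]\le Ma_k(M). \tag{10}$$
Let $x,x'\in B_{r/16}$ be points where $|D_k|\ge0.99M$. Apply (7) at both points and average over $B_{|x-x'|}(x)$. This gives
$$|D_k(x)-D_k(x')|\le C_1M(|x-x'|/r)^\alpha. \tag{11}$$
Fix $\vartheta\le1/16$ with $C_1(2\vartheta)^\alpha\le0.002$ and $\vartheta^{1/4}\le0.995^2$. There are two cases.

1. $|D_k|\le0.995M$ a.e. in $B_{\vartheta r}$. Then (10) holds again with $\vartheta r$ and $0.995M$ in place of $r$ and $M$.
2. $|D_k|>0.995M$ on a subset of $B_{\vartheta r}$ of positive measure. By (11), $|D_k|$ then essentially omits the interval $[0.99M,0.993M]$ on that ball. An $H^1$ function on a ball that omits an interval stays on one side of it. So $|D_k|>0.99M$ a.e. there, and (11) holds for almost all $x,x'\in B_{\vartheta r}$.

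Iterating gives $\operatorname{osc}_{B_\rho}D_k\le CM(\rho/r)^\beta$ for $\rho\le r$, where $\beta=\min\{\alpha,\log0.995/\log\vartheta\}$.

By the supremum bound, (10) holds on small interior balls with $r$ and $M$ independent of large $k$. Hence $D_k\to Du$ locally uniformly and $Du\in C^\beta_{\rm loc}$. Estimate (5) follows by letting $k\to\infty$ and then $\rho\uparrow R$. Finally, $\Delta u=2\operatorname{div}Du$ gives $u\in C^{1,\beta}_{\rm loc}$. ∎

## 5. Regular solutions

In Sections 5 and 6 we assume $11/5\le p\le5/2$, $a(0)>0$ and $\|u_0\|_2\le K$. Constants may depend on $p,c_0,K$ and an upper bound for $a(1)$. **They depend on a lower bound for $a(0)$ only when $p>2.26$.** Put
$$I=\int a(|Du|)|\nabla Du|^2,\qquad J=\int a(|Du|)|Du_t|^2.$$
On $\mathbb T^3$ or on a unit ball, the Hölder and Sobolev inequalities give
$$\int|f||w|^2\le C\|f\|_q\|w\|_2^{2-3/q}\|w\|_{H^1}^{3/q}\qquad(q\ge2). \tag{12}$$

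Call a solution *regular* if, on bounded time intervals,
$$u\in L^\infty H^1\cap L^2H^2,\quad\nabla u\in L^pL^{3p},\quad u_t\in L^\infty L^2\cap L^2H^1,\quad I,J\in L^1.$$
The next lemma is the known higher differentiability method [MNRR, BMM]. We include the proof to track the constants.

**Lemma 5.** *If $u_0$ is a solenoidal trigonometric polynomial, there is a global regular solution. It satisfies*
$$\|\nabla u(t)\|_2^2\le C(1+1/t). \tag{13}$$

*Proof.* Use Fourier–Galerkin approximations. Let $y=\|\nabla u\|_2^2$ and $\Phi=\|\nabla u\|_p^p$. The energy equality gives $\int_0^\infty\Phi\le C$. Testing with $-\Delta u$ gives $y'/2+I\le\|\nabla u\|_3^3$. The inequalities of Korn, Sobolev and Hölder give
$$\|\nabla u\|_{3p}^p\le C(I+\Phi),\qquad\|\nabla u\|_3^3\le y^{\frac{3-p}2}\Phi^{\frac{3p-5}4}\big(\|\nabla u\|_{3p}^p\big)^{\frac{3(3-p)}4}.$$
Thus $y'+I\le C\Phi(1+y^\lambda)$ with $\lambda=2(3-p)/(3p-5)\le1$. Gronwall's lemma gives the spatial bounds, and also $1+y(t)\le C(1+y(t'))$ for $t'<t$. Averaging over $t'\in(0,t)$ proves (13).

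Differentiating the equation in time gives $\frac12\frac d{dt}\|u_t\|_2^2+J\le\int|Du||u_t|^2$. Use (12) with $q=3p$, together with $J\ge a(0)\|Du_t\|_2^2$. The resulting Gronwall coefficient is a multiple of $1+\|\nabla u\|_{3p}^{2p/(2p-1)}\in L^1$. Since $u_t(0)$ is bounded in $L^2$, the remaining bounds follow. They depend on $a(0)$ and $u_0$, and will be used only qualitatively.

The Aubin–Lions lemma gives strong convergence of the gradients. The bounds pass to the limit by lower semicontinuity. ∎

Every regular solution satisfies, for almost every $T$,
$$\int_0^Tt\|u_t\|_2^2\le K^2+\int_0^Tt\|u\cdot\nabla u\|_2^2, \tag{14}$$
$$T^2\|u_t(T)\|_2^2+2\int_0^Tt^2J\le2\int_0^Tt\|u_t\|_2^2+2\int_0^Tt^2\!\int|Du||u_t|^2. \tag{15}$$
For (14), test with $tu_t$ and use $2\iint W(Du)\le\iint S(Du):Du\le K^2$.

For (15), apply (3) to $u$ and $u(\cdot+h)$, multiply by $t^2/h^2$, integrate, and let $h\to0$. The difference quotients converge in $L^2H^1$ and are bounded in $L^\infty L^2$. So the right side converges by (12) with $q=3p$, and Fatou's lemma applies on the left.

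## 6. The estimate near the initial time

For a regular solution define $g(t)$ as follows. If $p\le2.26$, put $g=\|Du\|_\infty$. If $p>2.26$, let $g(t)$ be the least nonnegative number such that
$$\int|Du(t)||w|^2\le\frac{a(0)}2\|Dw\|_2^2+g(t)\|w\|_2^2\quad\text{for all solenoidal }w\in H^1. \tag{16}$$
Inequality (16) holds in both cases. Put
$$N(T)=\operatorname*{ess\,sup}_{t<T}t^2\|u_t\|_2^2+\int_0^Tt^2J\,dt.$$

**Lemma 6.** *Let $u$ be regular, and suppose that*
$$\int_0^t\|Du\|_p^p\le K_1t^\sigma\qquad(0<t\le1), \tag{17}$$
*where $\sigma\ge0$, and $\sigma>0$ if $p=11/5$. Then there are $C,d,\kappa>0$, which may also depend on $K_1$ and $\sigma$, such that*
$$\int_0^T\big(g+t\|u\cdot\nabla u\|_2^2\big)dt\le CT^\kappa(1+N(T))^d\qquad(T\le1).$$

*Proof.* Write $A\lesssim B$ if $A\le C(1+N(T))^dB$ for some such $C,d$. By dyadic summation, it suffices to show that the integral over $(t_0/2,t_0)$ is $\lesssim t_0^\kappa$ for each $t_0\le T$.

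**Step 0: rescaling.** Put
$$\ell=t_0^{2/(5p-6)},\qquad\delta=t_0\ell^{-5/2}=\ell^{(5p-11)/2}\le1,\qquad U(y,s)=\ell^{3/2}u(\ell y,t_0s).$$
On the torus of side $1/\ell$, write $D=DU$ and $S=\tilde a(|D|)D$, where $\tilde a(r)=\ell^{5(p-2)/2}a(\ell^{-5/2}r)$. Then
$$f:=U_s+\delta\,U\cdot\nabla U=\operatorname{div}S-\nabla P. \tag{18}$$
The function $\tilde a$ satisfies (2) with the same $c_0$, and $\tilde a(r)\le C(\ell^{5/2}+r)^{p-2}$. The constant function $\ell^{5/2}$ has $L^p$ norm at most $1$ on this torus.

We abbreviate $\tilde a(|D|)$ to $\tilde a$ and put $\tilde J=\int\tilde a|D_s|^2$. For $s\in(1/4,1)$, scaling gives
$$\|U\|_2\le K,\qquad\|U_s\|_2\lesssim1,\qquad\int_{1/4}^1\tilde J\lesssim1,\qquad\int_{1/4}^1\|D\|_p^p\le K_1t_0^\sigma. \tag{19}$$
The energy equality gives $c_0\|D\|_p^p\le-\int U_s\cdot U$. Therefore, for almost every such $s$,
$$\|\nabla U\|_p+\|\tilde a\|_{p/(p-2)}+\|S\|_{p'}\lesssim1. \tag{20}$$

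**Step 1: local higher differentiability.** Extend $U$ periodically, and put $\Lambda(s)=\sup_y\|\nabla U(s)\|_{L^{3p}(B_1(y))}$. This is finite for almost every $s$. We claim
$$\Lambda^p\lesssim1+\tilde J^{1/2}. \tag{21}$$

Take $\eta\in C_c^\infty(B_2(y))$ equal to $1$ on $B_1(y)$. Differentiate (18) in $y_k$, test with $\eta^2\partial_kU$, and sum over $k$. Difference quotients justify this at almost every time, since $U\in H^2\cap W^{1,p}$, $f\in L^2$ and $S,P\in W^{1,p'}$.

By (18), $|\nabla S|+|\nabla P|\le C(\tilde a|\nabla D|+|f|)$ pointwise. Young's inequality therefore gives
$$\int\eta^2\tilde a|\nabla D|^2\le C\int_{B_2}\big(\tilde a|\nabla U|^2+|f||\nabla U|\big)+C\Big|\int\eta^2f\cdot\Delta U\Big|.$$
Since $\Delta U=2\operatorname{div}D$ and $|D|^2/\tilde a\le C|D|^{4-p}$, integration by parts gives
$$\Big|\int\eta^2U_s\cdot\Delta U\Big|\le C\int_{B_2}\big(|D_s||D|+|U_s||D|\big)\lesssim1+\tilde J^{1/2}.$$
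Another integration by parts, using $\operatorname{div}U=0$, bounds the convective terms by
$$C\int_{B_2}(|U|^3+|\nabla U|^3)\lesssim1+\Lambda^{3(3-p)/2}.$$
Here we interpolated $\nabla U$ between $L^p$ and $L^{3p}$. Sobolev's inequality for $|D|^{p/2}$ and Korn's inequality on $B_1(y)$ now yield
$$\Lambda^p\lesssim1+\tilde J^{1/2}+\Lambda^{3(3-p)/2}.$$
As $3(3-p)/2<p$, this proves (21).

**Step 2: the convective term.** Morrey's inequality gives $\|U\|_\infty+[U]\lesssim1+\Lambda$. Hence
$$\|U\cdot\nabla U\|_2\le\|U\|_{2p/(p-2)}\|\nabla U\|_p\lesssim(1+\Lambda)\|D\|_p.$$
By (20) and (21), $\Lambda^4\lesssim1+\tilde J$ and $\|D\|_p^4\lesssim\|D\|_p^p$. Cauchy–Schwarz and (19) then give
$$\int_{t_0/2}^{t_0}t\|u\cdot\nabla u\|_2^2dt\le\delta^2\int_{1/2}^1\|U\cdot\nabla U\|_2^2ds\lesssim\delta^2t_0^{\sigma/2}.$$
Under our hypotheses this is a positive power of $t_0$.

**Step 3: the bound on $g$ for $p>2.26$.** Put $\nu=\tilde a(0)=a(0)\ell^{5(p-2)/2}$. Sum (12), with $q=3p$, over unit balls of bounded overlap. For solenoidal $w$ we have $\|\nabla w\|_2^2=2\|Dw\|_2^2$, so Young's inequality gives
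$$\delta\int|D||w|^2\le\frac\nu2\|Dw\|_2^2+\Big(\nu+C(\delta^{2p}/\nu)^{\frac1{2p-1}}\Lambda^{\frac{2p}{2p-1}}\Big)\|w\|_2^2.$$
Scaling back shows that the expression in large parentheses bounds $t_0g(t_0s)$. By (19) and (21),
$$\int_{t_0/2}^{t_0}g\,dt\lesssim\nu+(\delta^{2p}/\nu)^{\frac1{2p-1}},\qquad\frac{\delta^{2p}}\nu=\frac{\ell^{(10p^2-27p+10)/2}}{a(0)}.$$
For $p\ge2.26$ we have $10p^2-27p+10\ge0.056$. So both terms are bounded by positive powers of $t_0$.

**Step 4: the bound on $g$ for $p\le2.26$.** Define $F=\Pi S$ on the torus, with the multiplier equal to zero at frequency zero. Then $\operatorname{div}(S-F)$ is a gradient, so $U(s)$ solves (4). By (18), we also have
$$F=2\Delta^{-1}D_s+\delta\,\Pi(U\otimes U). \tag{22}$$
For $s\in(1/2,1)$ set
$$\mathcal M(s)=\sup_{0<\tau\le1/4}\frac1\tau\int_{s-\tau}^s(1+\tilde J^{1/2}).$$
Then $\mathcal M\ge1$, and the maximal theorem gives $\|\mathcal M\|_{L^2(1/2,1)}\lesssim1$. We claim that $[F(s)]\lesssim\mathcal M(s)$.

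By (20), $\|F_s\|_{p'}\le C\|\tilde aD_s\|_{p'}\lesssim\tilde J^{1/2}$. The field $V=|D|^{(p-2)/2}D$ satisfies $\|V_s\|_2\le C\tilde J^{1/2}$ and $|D(s)-D(s')|^p\le C|V(s)-V(s')|^2$. Hence, for $\tau\le1/4$,
$$\|F(s)-F(s-\tau)\|_{p'}\lesssim\tau\mathcal M(s),\qquad\|D(s)-D(s-\tau)\|_p\lesssim\tau^{2/p}\mathcal M(s).$$

Let $\Delta_j$, $j\ge1$, be the Littlewood–Paley projection to frequencies of size $2^j$. Split $F(s)$ into its average over $(s-\tau,s)$ and the remainder, and use (22) for the average. Note that $[U\otimes U]\lesssim(1+\Lambda)^2\lesssim1+\tilde J^{1/2}$. Bernstein's inequalities, which are uniform for tori of side at least $1$, give
$$\|\Delta_jF(s)\|_\infty\lesssim\Big(2^{3j/p'}\tau+2^{(3/p-2)j}\tau^{2/p-1}+2^{-j/4}\Big)\mathcal M(s).$$
Choose $\tau=4^{-j}$. The first two terms become $2^{(1-3/p)j}$ and $2^{-j/p}$, and both are at most $2^{-j/4}$. The remaining low-frequency part of $F$ has $C^1$ norm at most $C\|S\|_{p'}\lesssim1$. This proves the claim.

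Theorem 2 now gives, for $R\le1$,
$$\|D(s)\|_\infty\lesssim R^{-3/p}\|D(s)\|_p+R^{1/(4(p-1))}\mathcal M(s).$$
Take $R=t_0^{\sigma/6}$ and use (19). Then
$$\int_{t_0/2}^{t_0}g\,dt=\delta\int_{1/2}^1\|D\|_\infty\,ds\lesssim\delta\,t_0^{\sigma/36},$$
which is again a positive power of $t_0$. ∎

**Proposition 7.** *The solutions of Lemma 5 satisfy $\int_0^Tg\le C(T)$ for every $T$. If $p=11/5$, the constant depends also on $\varepsilon>0$ and on an upper bound for $\|u_0\|_{H^\varepsilon}$.*

*Proof.* We first verify (17). For $p>11/5$ it holds with $\sigma=0$, by the energy equality.

For $p=11/5$, split $u_0$ at frequency $n\ge1$ and test the equation with the low-frequency part. For $t\le1$ this gives
$$c_0\int_0^t\|Du\|_p^p\le\tfrac12\big(\|u_0\|_2^2-\|u(t)\|_2^2\big)\le\int u_0\cdot(u_0-u(t))\le Cn^{-\varepsilon}+Cn^{5/2}t^{1/p}.$$
The choice $n=t^{-1/(5p)}$ yields (17) with $\sigma>0$.

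For a regular solution $N(1)$ is finite, so $g\in L^1(0,1)$ by Lemma 6. Thus
$$\Psi(T)=\int_0^T(t+t^2g)\|u_t\|_2^2\,dt$$
is continuous, with $\Psi(0)=0$. By (15) and (16), $N\le4\Psi$. By (14) and Lemma 6,
$$\Psi(T)\le K^2+CT^\kappa(1+\Psi(T))^{d+1}.$$
Choose $T_0\le1$ with $CT_0^\kappa(K^2+2)^{d+1}<1$. By continuity, $\Psi(T_0)\le K^2+1$. Lemma 6 then gives $\int_0^{T_0}g\le C$.

This argument uses only regularity and (17), so it can be restarted at any later time. The step length stays bounded below. For $p>11/5$ this follows from $\|u(t)\|_2\le K$. For $p=11/5$ it follows from the uniform $H^1$ bound (13) on $[T_0,\infty)$. ∎

## 7. Proof of Theorem 1

For $p\ge5/2$ the statement is Ladyzhenskaya's theorem. It follows from (3), (12) with $q=p$, and Gronwall's lemma, since $2p/(2p-3)\le p$.

Let $11/5\le p<5/2$. Let $u_0^k$ be the Fourier truncations of $u_0$. Let $u^k$ be the regular solution with datum $u_0^k$ and viscosity $a+1/k$, and let $g_k$ be its function $g$. Proposition 7 bounds $\int_0^Tg_k$ uniformly in $k$. This includes the case $a(0)=0$, $p\le2.26$, because the constants then need no lower bound on the viscosity at zero.

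Let $v$ be any weak solution of (1), and put $w=u^k-v$. As in (3),
$$\frac12\frac d{dt}\|w\|_2^2+a(0)\|Dw\|_2^2\le\int|Du^k||w|^2+\frac1k\|Du^k\|_2\|Dw\|_2.$$
If $p\le2.26$, the integral on the right is at most $g_k\|w\|_2^2$. If $p>2.26$, use (16) and note that $(a(0)+1/k)/2\le a(0)$ for large $k$. In either case, Gronwall's lemma and the energy bounds give
$$\sup_{t\le T}\|u^k(t)-v(t)\|_2^2\le C\big(\|u_0^k-u_0\|_2^2+1/k\big)\longrightarrow0.$$
So every weak solution is the limit of the same sequence. This proves uniqueness.

For $p\le2.26$, lower semicontinuity and Fatou's lemma give $Dv\in L^1(0,T;L^\infty)$. For $p>11/5$, apply the same comparison to a weak solution $v$ with another datum $v_0$ and let $k\to\infty$. This gives
$$\sup_{t\le T}\|u(t)-v(t)\|_2\le C(K,T)\|u_0-v_0\|_2.\qquad∎$$
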